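\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theoremMAIN*}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title{Einstein metrics on connected sums of $S^3\times S^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the connected sum of any odd number of copies of $S^3\times S^d$, $d\geq 3$, carries an Einstein metric of positive scalar curvature. For $d=4$ these are the connected sums that admit no Sasakian structure. For $d=3$ they form an infinite family of $2$-connected Einstein $6$-manifolds.
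\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric $g$ is called positive Einstein if $\Ric_g=\lambda g$ for a constant $\lambda>0$. Connected sums of products of spheres are a basic test case for the existence of such metrics. Sha and Yang showed that $(S^a\times S^b)^{\#n}$ has a metric of positive Ricci curvature for all $a,b\geq 2$ and all $n$ (\cite{SY91}). Much less is known about the Einstein equation on these manifolds.

In dimension four, positive Einstein metrics with torus symmetry were recently found on $(S^2\times S^2)^{\#n}$ (\cite{Oz26}, \cite{LS26}, \cite{CS26}; see \cite{CS26} for independent work of Broder and Lafuente). In odd dimensions, Sasaki--Einstein geometry supplies examples on homotopy spheres (\cite{BGK05}, \cite{LST25}) and on the following connected sums.

\begin{theorem}[\cite{Ko07}, \cite{JKPW26}]\label{theorem:known}
The manifold $(S^2\times S^3)^{\#n}$ has a Sasaki--Einstein metric for every $n$. If $n$ is even, then so does a manifold homeomorphic to $(S^3\times S^4)^{\#n}$.
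\end{theorem}

The parity condition is forced by Hodge theory.

\begin{theorem}[\cite{Fu66}, \cite{BG67}]\label{theorem:ob}
The third Betti number of a compact Sasakian manifold of dimension at least $7$ is even.
\end{theorem}

In dimension six, every closed $2$-connected manifold is a connected sum of copies of $S^3\times S^3$ (\cite{Sm62a}), and none of these is K\"ahler. Two questions are therefore out of reach of K\"ahler and Sasakian methods:
\begin{enumerate}
\item Does $(S^3\times S^4)^{\#n}$ carry a positive Einstein metric for odd $n$?
\item Do infinitely many $2$-connected $6$-manifolds carry positive Einstein metrics?
\end{enumerate}
We answer both, with a construction that works in every dimension from six on.

\begin{theoremMAIN*}
For all integers $d\geq 3$ and $k\geq 1$, the smooth manifold
\[
(S^3\times S^d)^{\#(2k+1)}
\]
carries Einstein metrics with $\Ric_g=2g$ and arbitrarily small volume. In particular, its moduli space of Einstein metrics has infinitely many components.
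\end{theoremMAIN*}

Adding the product metrics and Theorem~\ref{theorem:known}, we obtain the following.

\begin{corollary}\label{corollary}
For every $n\geq 1$, some positive Einstein manifold is homeomorphic to $(S^3\times S^4)^{\#n}$. Every closed $2$-connected $6$-manifold whose Euler characteristic is divisible by $4$ carries a positive Einstein metric.
\end{corollary}

We know of no earlier Einstein metric on a closed $2$-connected $6$-manifold other than $S^6$ and $S^3\times S^3$. Our construction does not give an even number of summands, and we leave that case open for $d\neq 4$.

The metrics are built in two steps. First we insert $k$ copies of the product of a circle and the Riemannian Schwarzschild space into $(S^3/\Z_q)\times S^d$, with $q$ large. This creates topology, but also second homology. We then collapse a second circle, divide by an involution that removes this homology, and resolve the fixed locus by a family of Atiyah--Hitchin manifolds. The required manifold is a double cover of the result.

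The perturbation scheme follows Anderson's Dehn filling (\cite{An06}). The use of the Atiyah--Hitchin manifold to resolve the quotient of a short circle bundle goes back to Sen (\cite{Sen97}). It was carried out for K3 surfaces by Foscolo (\cite{Fo19}) and proposed along submanifolds, for $G_2$-metrics, by Y.~Li (\cite{Li20}). See \cite{St26} for static four-dimensional metrics with many black holes. Our argument uses special holonomy only on the Atiyah--Hitchin manifold itself.

\section{Resolutions of circle bundles}\label{section:construction}

This section describes two complete Ricci-flat manifolds and the closed manifolds built from them. The integers $d\geq 3$ and $k\geq 1$ are fixed throughout.

\medskip
Schwarzschild type: For $m\geq 4$ and $N=m-2$, the metric
\begin{equation}\label{eq:schw}
u^2d\tau^2+u^{-2}d\rho^2+\rho^2g_{S^{m-1}},\qquad u^2=1-\rho^{-N},\quad \tau\in\R/\tfrac{4\pi}{N}\Z,
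\end{equation}
is complete and Ricci-flat on $Z_S=\R^2\times S^{m-1}$. We call $\{\rho=1\}$ its core. Except in Section~\ref{section:nondeg}, we rescale it so that the circles have length $2\pi$ at infinity. Let $H$ be the trivial circle bundle over $\R^m\setminus\{0\}$, with trivial connection $\eta_H$.

\medskip
Atiyah--Hitchin type: Here $m=3$. The manifold
\[
\widetilde Z_A=\{(e,z)\in S^2\times\R^3 : e\perp z\}\big/(e,z)\sim(e,-z)
\]
is a plane bundle over its core $S^2=\{z=0\}$. Let $Z_A$ be its quotient by the free involution $e\mapsto -e$. Rotating $e$ about $z$ makes
\[
\widetilde H=\{(e,z): e\perp z,\ z\neq 0\}\quad\text{and}\quad H=\widetilde H/(e\sim -e)
\]
principal circle bundles over $\R^3\setminus\{0\}$. Let $\eta_H$ be the pullback of the $SO(3)$-invariant connection on $H|_{S^2}$. The complement of the core in $Z_A$ is the quotient of $H$ by $z\mapsto -z$. The manifold $Z_A$ has a complete $SO(3)$-invariant hyperk\"ahler metric that equals
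\[
(1-2/|z|)\,dz^2+(1-2/|z|)^{-1}\eta_H^2
\]
up to an exponentially decaying error (\cite{AH88}, \cite{GM86}).

\medskip
Thus, for $Z=Z_S$ and for $Z=Z_A$,
\begin{equation}\label{eq:ALF}
g_Z=dz^2+\eta_H^2+O(|z|^{-1}),\qquad |\Rm|=O(|z|^{-3}),
\end{equation}
and each derivative gains a factor $|z|^{-1}$.

We now define the first closed manifold. Use coordinates $a=(a_1,a_2)$ on $S^3\subset\C^2$ and $(v,t,w)$ on $S^d\subset\C\times\R\times\R^{d-2}$. The equator of $S^2=\mathbb{CP}^1$ is $\{\im(\bar a_1a_2)=0\}$. Put
\[
K_0=\left\{\left[\cos\tfrac{\pi j}{k}:\sin\tfrac{\pi j}{k}\right] : 1\leq j\leq k\right\}\times\{t=0,\ w=0\}\subset S^2\times S^d.
\]
This is a union of $k$ circles of codimension $d+1$.

Let $q$ be a positive even integer. The lens space $L_q=S^3/\Z_q$ is the unit circle bundle of a Hermitian line bundle $\mathcal L_q\to S^2$. The function $(a_1^2+a_2^2)^{q/2}$ on $L_q$ extends to a fibrewise linear function $\sigma\colon\mathcal L_q\to\C$, which is a unitary trivialization over the equator. Let $\varphi$ be a smooth function of the distance to $K_0$ that is negative on a thin tube around $K_0$, vanishes transversally on its boundary, and is positive elsewhere. Define
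\[
Y_q=\{(\zeta,v,t,w)\in\mathcal L_q\times S^d : |\zeta|^2=\varphi\}.
\]
Equivalently, $Y_q$ arises from $L_q\times S^d$ by replacing $K_0\times S^1\times D^{d+1}$ with $K_0\times Z_S$, where $m=d+1$.

The following maps act on $Y_q$:
\[
\begin{aligned}
\xi_\theta(\zeta,v,t,w)&=(e^{i\theta}\zeta,e^{i\theta}v,t,w),&
\iota(\zeta,v,t,w)&=(\bar\zeta,\bar v,-t,w),\\
\alpha(\zeta,v,t,w)&=(-\zeta,v,-t,w),&
\beta(\zeta,v,t,w)&=(-\beta_0\zeta,v,t,w),
\end{aligned}
\]
where $\beta_0$ is induced by $(a_1,a_2)\mapsto(a_1,-a_2)$. Let $\gamma$ be induced by the real rotation of $\C^2$ through $\pi/k$. Let $\Gamma$ be generated by $\alpha$, $\beta$, $\gamma$ and the group $O(d-2)$ acting on $w$. It commutes with $\xi$ and $\iota$. Let $G$ be the compact group generated by $\Gamma$, $\xi$ and $\iota$.

The circle action $\xi$ is free, because $\zeta$ and $v$ never vanish together. Put $B=Y_q/\xi$ and define
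\[
\Phi\colon B\to\R^3,\qquad \Phi=\big(t,\ \im(\bar a_1a_2),\ \im(\bar v\,\sigma(\zeta))\big).
\]
We have $\Phi\circ\iota=-\Phi$, and $K:=\Phi^{-1}(0)$ is the fixed set of $\iota$ in $B$. A point of $K$ has a representative with $\sigma$ and $v$ real. There the differentials of the components of $\Phi$ are $dt$, $d\im(\bar a_1a_2)$ and $v\,d\im\sigma-\sigma\,d\im v$, so $\Phi$ is transverse to $0$. Moreover $\Phi$ is equivariant for a homomorphism $\Gamma\to SO(3)$: the maps $\alpha$ and $\beta$ act by $\mathrm{diag}(-1,1,-1)$ and $\mathrm{diag}(1,-1,-1)$, and the other generators act trivially. The fixed set $\widehat K$ of $\iota$ in $Y_q$ is a double cover of $K$.

Fix a $G$-invariant metric on $Y_q$. The orthogonal factor in the polar decomposition of $d\Phi$ frames the normal bundle of $K$. The exponential map then identifies a tube around $K$ with $K\times D^3$, with normal coordinate $x$. Near $K$ we have $\langle\Phi,x\rangle>0$ for $x\neq0$, so after an equivariant linear interpolation we may assume that $\Phi=x$ there. We identify the circle fibres along each normal geodesic by parallel transport.

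For a positive odd integer $p$, consider the circle bundle
\[
E_p=(Y_q/\Z_p)\otimes\Phi^*\widetilde H\longrightarrow B\setminus K,
\]
where $\Z_p$ acts through $\xi$. The involution $\iota$ acts on both factors, on the second by $(e,z)\mapsto(e,-z)$, and reverses both circle actions. Near $K$, the quotient $E_p/\iota$ is the complement of the cores in
\[
(\widehat K\times\widetilde Z_A)/\Z_2,
\]
where $\Z_2$ acts by the deck transformation of $\widehat K$ and by $e\mapsto -e$. Adding the cores gives a closed manifold $M_p$ of dimension $d+3$ with a $\Gamma$-action. Its diffeomorphism type does not depend on the auxiliary choices, since these can be joined by paths.

The half-turn of the circles extends to a free involution of $M_p$. The quotient $\overline M_p$ is obtained from
\[
\big((Y_q/\Z_{2p})\otimes\Phi^*H\big)/\iota
\]
by adding the cores of $K\times Z_A$.

\section{Topology of the resolutions}\label{section:topology}

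We first treat $d=3$, and then use the action of $O(d-2)$ to pass to every $d$. Put $\overline B=B/\iota$.

\begin{lemma}\label{lemma:base}
Let $d=3$. Then $B$ is simply connected, $K$ is a connected surface with $\chi(K)=-2k$, and $\overline B$ is $2$-connected.
\end{lemma}

\begin{proof}
The manifold $B'=(L_q\times S^3)/\xi$ is an $S^3$-bundle over $S^2$, trivialized over the equator by $\sigma$. The involution $\iota$ covers the reflection in the equator. It acts on the fibres over the equator by $(v,t,w)\mapsto(\bar v,-t,w)$, so its fixed set in $B'$ is a torus.

We obtain $B$ from $B'$ by $k$ equivariant surgeries, each replacing $S^1\times D^4$ with $D^2\times S^3$. Here $\iota$ acts by a reflection on $S^1$ and $D^2$, and changes the signs of two coordinates of $\R^4$. Hence $B$ is simply connected, and $K$ arises from the torus by replacing $k$ copies of $S^0\times D^2$ with $D^1\times S^1$. This gives the claims on $K$.

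Note that $S^3/\iota\cong S^3$. The space $B'/\iota$ is obtained from $S^1\times(S^3/\iota)$ by attaching a $2$-cell along $S^1$ and a $5$-cell, so it is $2$-connected. The pieces $(S^1\times D^4)/\iota$, $(D^2\times S^3)/\iota$ and $(S^1\times S^3)/\iota$ are $2$-connected as well. Indeed, the first is contractible, the second retracts to $S^3/\iota$, and the third is the double mapping cylinder of $S^3\to S^3/\iota$. By van Kampen and Mayer--Vietoris, the surgeries do not change $\pi_1$ or $\mathrm H_2$ of the quotient.
\end{proof}

\begin{lemma}\label{lemma:six}
Let $d=3$. Then $M_p$ is $2$-connected and $\chi(M_p)=-4k$.
\end{lemma}

\begin{proof}
The natural map $M_p\to\overline B$ has circle fibres off $K$, and its fibres over $K$ are the core spheres. Hence $\chi(M_p)=2\chi(K)=-4k$.

Since $B\setminus K$ is simply connected, the group $\pi_1((B\setminus K)/\iota)=\Z_2$ is generated by a loop in a normal slice of $K$. So $\pi_1(E_p/\iota)$ is generated by loops inside a single copy of $\widetilde Z_A$. This group surjects onto $\pi_1(M_p)$, and $\widetilde Z_A$ is simply connected. Thus $M_p$ is simply connected.

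Let $F$ be a field, and consider the Leray spectral sequence of $M_p\to\overline B$ with coefficients in $F$. We have $E_2^{2,0}=\mathrm H^2(\overline B,F)=0$. The first direct image sheaf is the sign local system of the covering $B\setminus K\to\overline B\setminus K$, extended by zero. So $E_2^{1,1}$ equals $\mathrm H^1(\overline B,K;F)$ in characteristic $2$, and is a summand of $\mathrm H^1(B,K;F)$ otherwise. Both groups vanish by Lemma~\ref{lemma:base}. As $K$ is connected, restriction to one core sphere $S$ is therefore injective on $\mathrm H^2(M_p,F)$. It remains to show that $[S]=0$ in $\mathrm H_2(M_p,F)$.

Consider the part of $Y_q$ over $[1:0]\in S^2$ on which $t=0$ and $w\geq0$. In the coordinates $(\sigma,v)$ it is a $3$-sphere in $\C^2$, on which $\xi$ acts by scalars and $\iota$ by conjugation. Its image in $B$ is a copy of $\mathbb{CP}^1$, and contains the disc $D=\{\im(\bar v\sigma)\geq0\}$. The boundary $\partial D=\mathbb{RP}^1$ lies in $K$, and its preimage in $\widehat K$ is connected. So the cores over $\partial D$ form the mapping torus of the antipodal map of $S$. This gives $2[S]=0$.

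On the interior of $D$, the vector $\Phi$ is a positive multiple of $e_3=(0,0,1)$. This is still true after the interpolation, because $\alpha\beta$ fixes $D$. Hence $E_p$ extends over the closed disc. We get a map from a solid torus to $M_p$ that sends its boundary homeomorphically onto the torus $T$ swept out by the circles $\{e\perp e_3\}$ in the cores over $\partial D$. On the other hand, carrying the hemisphere $\{\langle e,e_3\rangle\geq0\}$ once around the mapping torus gives a chain with boundary $T+S$ modulo $2$. So $[S]=0$ modulo $2$.

Thus $\mathrm H^2(M_p,F)=0$ for every field $F$, and $\mathrm H_2(M_p,\Z)=0$.
\end{proof}

\begin{proposition}\label{proposition:topology}
For every $d\geq 3$, every even $q$ and every odd $p$, the manifold $M_p$ is diffeomorphic to $(S^3\times S^d)^{\#(2k+1)}$.
\end{proposition}

\begin{proof}
The fixed set of $O(d-3)\subset O(d-2)$ in $M_p$ is the $6$-manifold $M'$ produced by the construction for $d=3$. It is the double of its half $W=\{w\geq0\}$. The manifold $W$ meets every $O(d-2)$-orbit of $M_p$ exactly once. Its interior points have orbits $S^{d-3}$, and $\partial W$ is the fixed set, with normal representation $\R^{d-2}$. Hence
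\[
M_p\cong (W\times S^{d-3})\cup(\partial W\times D^{d-2})=\partial V,\qquad V=W\times D^{d-2}.
\]

Since $W$ is a retract of $M'$, Lemma~\ref{lemma:six} shows that it is simply connected, with reduced homology free and concentrated in degree $3$. From $\chi(W)=\frac12\chi(M')=-2k$ we see that $V$ is homotopy equivalent to a wedge of $2k+1$ three-spheres. Also $\partial W$ is connected because $M'$ is simply connected. It follows from van Kampen's theorem that $\partial V$ is simply connected.

As $\dim V=d+4\geq7$, we can represent a basis of $\mathrm H_3(V,\Z)$ by disjoint embedded spheres. Their normal bundles are trivial because $\pi_2(SO)=0$. Joining their tubular neighbourhoods gives a boundary connected sum $V_0\subset V$ of $2k+1$ copies of $S^3\times D^{d+1}$, and the inclusion is a homotopy equivalence. By general position and excision, the complement is a simply connected $h$-cobordism. So $\partial V\cong\partial V_0$ by \cite{Sm62b}.
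\end{proof}

\section{Einstein metrics via gluing}\label{section:gluing}

In this section we reduce the existence of Einstein metrics on $Y_q$ and $\overline M_p$ to two linear conditions. With the conventions of \cite{Be87}, put
\[
L=\nabla^*\nabla-2\mathring R,\qquad P=\nabla^*\nabla-\Ric,\qquad \mathcal Bh=\delta h+\tfrac12d\tr h.
\]
The operator $L$ acts on symmetric $2$-tensors and $P$ acts on $1$-forms. We have $2\mathcal B\delta^*=P$. A metric invariant under a given group is called \emph{nondegenerate} if $L$ and $P$ are injective on invariant tensors.

We treat two cases at once. In each, $(Y,g_Y)$ is a closed manifold with $\Ric=2g_Y$ and a free isometric circle action, and $X$ is the manifold on which we seek an Einstein metric.

\begin{itemize}
\item \emph{Case S.} Here $Y=S^3\times S^d$, with the product of round metrics and the Hopf action. We take $X=Y_q$, $\eps=1/q$, $Z=Z_S$ and $m=d+1$, and we write $B=S^2\times S^d$ and $K=K_0$. The symmetry group of $X$ is $G$. That of $Y$ is the group $G_0$ generated by the Hopf circle, the rotations of $v$, $O(d-2)$, and the maps
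\[
t\mapsto -t,\qquad a_2\mapsto -a_2,\qquad (a,v,t,w)\mapsto(\bar a,\bar v,-t,w).
\]
\item \emph{Case A.} Here $Y=Y_q$ for a fixed $q$, with a $G$-invariant Einstein metric and the action $\xi$. We take $X=\overline M_p$, $\eps=1/(2p)$, $Z=Z_A$ and $m=3$, with $B$ and $K$ as in Section~\ref{section:construction}. The symmetry groups of $X$ and $Y$ are $\Gamma$ and $G$.
\end{itemize}

\begin{theorem}\label{theorem:gluing}
In either case, suppose that the following hold.
\begin{enumerate}
\item The metric $g_Y$ is nondegenerate.
\item Every solution of $Lh=0$ or $Ph=0$ on $\R^{\dim K}\times Z$ with $|h|\leq C(1+|z|)^{-1/2}$ vanishes. In Case S, this is required only of solutions invariant under translations and under the antipodal map of $S^{m-1}$.
\end{enumerate}
Then for all small $\eps$, the manifold $X$ has an invariant nondegenerate metric $g$ with $\Ric_g=2g$ and volume $O(\eps)$.
\end{theorem}

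\begin{proof}
\emph{The approximate metric.} Write $g_Y=g_B+f^2\eta^2$, where $\eta$ is a connection form of period $2\pi$, and put $f_K=f|_K$. Let $E$ be the circle bundle $Y/\Z_{1/\eps}$ over $B\setminus K$, tensored with $\Phi^*H$ in Case A. It has the connection $\eta_E=\eps^{-1}\eta+\eta_0$, where $\eta_0=0$ in Case S and $\eta_0=\Phi^*\eta_H$ in Case A.

The bundle $Y/\Z_{1/\eps}$ has a horizontal section over $K$. In Case S it is $\{\sigma=1\}$. In Case A it is the image of $\widehat K$, which is horizontal because $\iota^*\eta=-\eta$. Extend this section by parallel transport along normal geodesics. Let $x\in\R^m$ be the normal coordinate, defined in Case S by a parallel framing. Over a fixed tube we then have $E=K\times H$ and
\[
\eps\eta_E=\eps\eta_H+A,
\]
where $A$ is a smooth $1$-form on the tube that is independent of $\eps$ and vanishes at the points of $K$. Define
\[
g_{\rm out}=g_B+\eps^2f^2\eta_E^2\ \text{ on } E,\qquad
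g_{\rm in}=g_K+\eps^2f_K^2\,g_Z\ \text{ on } K\times Z.
\]
In Case A, $g_{\rm out}$ descends to $E/\iota$. Identify the two regions by $x=\eps f_Kz$.

Choose a smooth invariant function $r\geq\eps$ on $X$, comparable to $\max(\eps,\mathrm{dist}(\cdot,K))$, with $|\nabla^lr|\leq C_lr^{1-l}$. In this proof, $T=O(\mu)$ means that $r^l|\nabla^lT|\leq C_l\mu$ for all $l$. By \eqref{eq:ALF}, where $\eps\ll r\ll1$ both $g_{\rm in}$ and $g_{\rm out}$ equal
\[
g_K+dx^2+\eps^2f_K^2\eta_H^2+O(r+\eps/r).
\]
Interpolate between them by a cut-off function of $r/\sqrt\eps$ on $\sqrt\eps\leq r\leq2\sqrt\eps$. This gives an invariant metric $g_\eps$ on $X$ of volume $O(\eps)$.

Where $r\leq2\sqrt\eps$, the metric $g_\eps$ differs locally by $O(r)$ from the Ricci-flat product obtained by freezing $g_K$ and $f_K$. Where $r\geq\sqrt\eps$, it differs by $O(\eps/r)$ from $g_Y$ after the circles are locally unwrapped. Indeed, on a ball in $B$ of radius comparable to $r$, the connection $\eta_0$ has a potential of size $O(1/r)$. Hence $r^2\Rm=O(1)$, and $\mathcal E=\Ric_{g_\eps}-2g_\eps$ satisfies
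\begin{equation}\label{eq:error}
r^2\mathcal E=O\big(\min(r,\eps/r)\big).
\end{equation}

For $o\in X$, pull back $r(o)^{-2}g_\eps$ by the exponential map to a ball of small fixed radius in $T_oX$. These charts have uniformly bounded geometry. Let $|T|_{l,o}$ be the $C^{l,1/2}$-norm of $T$ in this chart, with $T$ rescaled so that its pointwise norm is unchanged. Put
\[
\|T\|_l=\sup_{o\in X}\,(r(o)/\eps)^{1/2}\,|T|_{l,o}.
\]
By \eqref{eq:error}, $\|r^2\mathcal E\|_0\leq C\eps^{1/4}$.

\medskip
\emph{The linear estimate.} Let $\mathcal D$ be the operator $L$ or $P$ of $g_\eps$. We claim that
\begin{equation}\label{eq:estimate}
\|h\|_2\leq C\|r^2\mathcal Dh\|_0
\end{equation}
for all small $\eps$ and all invariant $h$, with $C$ independent of $\eps$.

Suppose not. By the Schauder estimates there are $\eps_i\to0$ and invariant tensors $h_i$ such that $\|h_i\|_2$ is bounded, $\|r^2\mathcal Dh_i\|_0\to0$, and $(r/\eps_i)^{1/2}|h_i|$ has maximum $1$, attained at a point $o_i$. Put $r_i=r(o_i)$ and multiply $h_i$ by $(r_i/\eps_i)^{1/2}$, so that
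\[
|h_i(o_i)|=1,\qquad |h_i|\leq(r_i/r)^{1/2}.
\]
After passing to a subsequence, one of three situations occurs.

First, suppose that $r_i/\eps_i$ is bounded. After rescaling, we obtain a nonzero solution on $\R^{\dim K}\times Z$ that decays as in (2). In Case S, we may use $\gamma$ to assume that $o_i$ lies in the copy of $S^1\times Z_S$ at $[1:0]$. The maps $\xi_{\eps_i\theta}$ converge to translations. The product of $\alpha\beta$ and $-1\in O(d-2)$ acts as the antipodal map. So the limit has the required symmetries, contradicting (2).

In the other two situations $r_i/\eps_i\to\infty$. We work on $E$ and take the components of $h_i$ with respect to the unit vertical vector and horizontal lifts. At scale $r_i$ these components have bounded derivatives, and the lengths of the fibres tend to zero. So their limits are constant along the fibres.

Second, suppose that $r_i/\eps_i\to\infty$ and $r_i\to0$. After we rescale by $r_i$ and unwrap the circles, the metric becomes flat and the splitting becomes parallel in the limit. The components converge to harmonic functions on $\R^{\dim K}\times(\R^m\setminus\{0\})$ that are bounded by $C|x|^{-1/2}$ and do not all vanish. Since $\frac12<m-2$, the singularity along $x=0$ is removable. The mean value property on large balls then shows that they all vanish, a contradiction.

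Third, suppose that $r_i$ is bounded away from zero. The limit is a nonzero circle-invariant solution of $\mathcal Dh=0$ on the part of $Y$ over $B\setminus K$, bounded by $C\,\mathrm{dist}(\cdot,K)^{-1/2}$. Again the singularity is removable. The limit inherits the symmetries of the $h_i$, together with $\iota$ in Case A. It is therefore $G_0$-invariant in Case S and $G$-invariant in Case A. This contradicts (1), and proves \eqref{eq:estimate}.

\medskip
\emph{The nonlinear equation.} We solve
\begin{equation}\label{eq:gauged}
\Ric_g-2g+\delta_g^*\mathcal B_{g_\eps}h=0,\qquad g=g_\eps+h,
\end{equation}
for an invariant tensor $h$. The left side equals
\[
\mathcal E+\tfrac12Lh+\tfrac12(\mathcal E\circ h+h\circ\mathcal E)+Q(h).
\]
Since $r\geq\eps$, for $\|h\|_2$ and $\|h'\|_2$ small we have
\[
\|r^2(Q(h)-Q(h'))\|_0\leq C(\|h\|_2+\|h'\|_2)\,\|h-h'\|_2.
\]
The operator $L$ is elliptic and self-adjoint, so \eqref{eq:estimate} shows that it is invertible on invariant tensors, with a uniform bound. The contraction principle gives an invariant solution with $\|h\|_2\leq C\eps^{1/4}$. It is smooth by elliptic regularity.

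The operators $L$ and $P$ of $g$ differ from those of $g_\eps$ by $O(\eps^{1/4})$ in the operator norm of \eqref{eq:estimate}. So they also satisfy \eqref{eq:estimate}, and $g$ is nondegenerate. Applying $\mathcal B_g$ to \eqref{eq:gauged} and using the Bianchi identity gives $P_g(\mathcal B_{g_\eps}h)=0$. Hence $\mathcal B_{g_\eps}h=0$, and $\Ric_g=2g$.
\end{proof}

\section{Nondegeneracy of the model spaces}\label{section:nondeg}

We now verify the hypotheses of Theorem~\ref{theorem:gluing}. On functions, $\Delta=-\nabla^*\nabla$.

\begin{proposition}\label{proposition:product}
The product metric on $S^3\times S^d$ with $\Ric=2g$ is nondegenerate for $G_0$.
\end{proposition}

\begin{proof}
The eigenvalues of $-\Delta$ on Hopf-invariant functions on $S^3$ are $0,8,24,\dots$. On $S^d$ they are $2l(l+d-1)/(d-1)$, which is at most $3$ for $l\leq1$ and exceeds $4$ for $l\geq2$. So $4$ is not an eigenvalue on invariant functions on the product.

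Symmetric tensors split in a parallel way into multiples of the two factor metrics, trace-free tensors on the factors, and mixed tensors. On the first kind, $L=-\Delta-4$, which is injective on invariant functions. On the second kind $\mathring R<0$, so $L>0$. On the third, $L=\nabla^*\nabla>0$.

Let $V$ be an invariant $1$-form with $PV=0$. Then $-\Delta\delta V=4\delta V$, so $\delta V=0$, and the Bochner formula shows that $V$ is Killing. Its component on $S^3$ commutes with the Hopf action and with $\beta_0$, so it lies in the diagonal subalgebra of $\mathfrak u(2)$. Its component on $S^d$ commutes with the reflections in the coordinates $t$ and $w$, so it is a rotation of $v$. Conjugation changes the sign of both components. Hence $V=0$.
\end{proof}

\begin{lemma}\label{lemma:decay}
Let $Z=Z_S$ or $Z_A$.
\begin{enumerate}
\item A tensor $T$ on $\R^j\times Z$ with $\nabla^*\nabla T=0$ and $|T|\leq C(1+|z|)^{-1/2}$ vanishes.
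\item Let $\psi\geq0$ be a continuous function on $Z$ that tends to zero. If $\Delta\psi\geq-C(1+|z|)^{-3}\psi$ where $\psi>0$, then $\psi=O(|z|^{2-m})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), a limit of translates of $T$ attains the supremum of $|T|$. The norm of this limit is subharmonic, hence constant, hence zero.

For (2), we have $\Delta|z|^s=s(s+m-2)|z|^{s-2}+O(|z|^{s-3})$ by \eqref{eq:ALF}. So $1+|z|^{-1/2}$ and $|z|^{2-m}-|z|^{3/2-m}$ are positive supersolutions for large $|z|$. The first makes the maximum principle valid there, and a multiple of the second bounds $\psi$.
\end{proof}

Part (1) proves hypothesis (2) of Theorem~\ref{theorem:gluing} for $P$. It also disposes of the trace of a solution of $Lh=0$, and of all components of $h$ that involve $\R^j$. It remains to consider trace-free tensors with values in $\mathrm{Sym}^2T^*Z$.

\begin{proposition}\label{proposition:AH}
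Hypothesis (2) of Theorem~\ref{theorem:gluing} holds for $Z_A$.
\end{proposition}

\begin{proof}
The trace-free symmetric tensors on $Z_A$ form the bundle $\Lambda^+\otimes\Lambda^-$, and the K\"ahler forms trivialize $\Lambda^+$. So $h$ is a triple of anti-self-dual forms $\omega$ on $Z_A$, depending on a point of $\R^j$. Each satisfies $(-\Delta_{\R^j}+\Delta_{\rm Hodge})\omega=0$.

We argue as in \cite[Appendix~A]{Wa13}. Since $\Delta_{\rm Hodge}\geq0$, a cut-off function gives
\[
\int_{B_R}|\nabla_{\R^j}\omega|^2\leq CR^{-2}\int_{B_{2R}}|\omega|^2
\]
on large balls. The same holds for all derivatives of $\omega$ along $\R^j$. Volume growth is polynomial, so the derivatives of high order vanish. Thus $\omega$ is a bounded polynomial on $\R^j$, and hence constant along $\R^j$.

Now $\Delta_{\rm Hodge}\omega=0$ on $Z_A$. The Weitzenb\"ock formula and Lemma~\ref{lemma:decay} give $|\omega|=O(|z|^{-1})$, and the Schauder estimates give $|\nabla\omega|=O(|z|^{-2})$. Integration by parts shows that $\omega$ is closed. A closed anti-self-dual form satisfies $|\nabla\omega|^2\geq\frac32|\nabla|\omega||^2$ (\cite{Se91}). Therefore Lemma~\ref{lemma:decay} applies to $|\omega|^{1/2}$, so $|\omega|=O(|z|^{-2})$ and $\omega\in L^2$.

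By \cite[\S4.2]{Hi00}, the space of $L^2$ harmonic forms on $\widetilde Z_A$ is one-dimensional, and the deck transformation acts on it by $-1$. So $\omega=0$.
\end{proof}

The next statement is a Riemannian version of the perturbative uniqueness of the Schwarzschild black hole (compare \cite{Kod04}). We need it also for tensors that are not invariant under the circle.

\begin{proposition}\label{proposition:schw}
Let $m\geq4$, and let $h$ be a solution of $Lh=0$ on $Z_S$ that tends to zero and is invariant under the antipodal map. Then $h=0$. Thus hypothesis (2) of Theorem~\ref{theorem:gluing} holds in Case S.
\end{proposition}

\begin{proof}
We use the normalization \eqref{eq:schw}, in which $N\geq2$. By Lemma~\ref{lemma:decay} and the Schauder estimates, $|\nabla^lh|=O(\rho^{-N-l})$. Both $\tr h$ and $\delta h$ are annihilated by $\nabla^*\nabla$, so they vanish. Hence $h$ solves the linearized equation $\Ric'(h)=0$.

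We will use the following observation.
\begin{itemize}
\item[($*$)] If $h=\mathcal L_Vg$ away from the core, where the vector field $V$ is bounded and tends to zero, then $h=0$.
\end{itemize}
Indeed, $\mathcal Bh=0$ gives $\nabla^*\nabla V=0$. Since $\log u$ is harmonic, $|V|+\mu\log u$ is subharmonic for every $\mu>0$. It tends to $-\infty$ at the core and to $0$ at infinity, so it is nonpositive. Letting $\mu\to0$ gives $V=0$.

Split $h$ into a part with mean zero along the circles and two circle-invariant parts, one odd and one even under $\tau\mapsto-\tau$. Each part satisfies the hypotheses, so we treat them separately.

\medskip
\emph{Mean zero.} Put $b=\rho^{-N}$ and $\kappa=b/\rho^2$. The sectional curvatures are $\frac12N(N+1)\kappa$ on the factor $\R^2$, $-\frac12N\kappa$ on mixed planes, and $\kappa$ on the sphere. Let $h_0$ be the unit tensor proportional to $(N+1)g|_{\R^2}-2g|_{S^{m-1}}$. Then $\mathring R$ equals $\frac12N(N+3)\kappa$ on $h_0$, equals $\frac12N\kappa$ on mixed tensors, and is nonpositive on the orthogonal complement. Write $h=yh_0+h_1+h_2$ accordingly. Then
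\begin{equation}\label{eq:energy}
\int|\nabla h|^2=2\int\langle\mathring Rh,h\rangle\leq\int\kappa\left(N(N+3)y^2+N|h_1|^2\right).
\end{equation}

Let $\nabla'$ denote differentiation along the planes $\R^2\times\{\mathrm{pt}\}$. The splitting and $h_0$ are parallel along them, so $|\nabla h|^2\geq|\nabla'y|^2+|\nabla'|h_1||^2$. For a positive function $\psi(\rho)$, the radial energy of a function $y$ is at least $-\int(\Delta\psi/\psi)y^2$, provided the boundary terms vanish. Direct computation gives
\[
-\frac{\Delta b}{b}=N^2\kappa,\qquad
-\frac{\Delta(ub)}{ub}=2N^2\kappa-\frac{N^2b^2}{4\rho^2u^2}.
\]
The first identity yields $\int|\nabla'|h_1||^2\geq N^2\int\kappa|h_1|^2$. The function $y$ has mean zero on the circles. So it vanishes on the core, and its angular energy is at least $\frac14N^2\int y^2/u^2$. With the second identity we get
\[
\int|\nabla'y|^2\geq\int\left(2N^2\kappa+\frac{N^2}{4}\cdot\frac{1-b^2/\rho^2}{1-b}\right)y^2.
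\]
For $\rho>1$ the last fraction exceeds $1+b>2\kappa$. So the bracket exceeds $\frac52N^2\kappa\geq N(N+3)\kappa$. Since also $N^2>N$, inequality \eqref{eq:energy} forces $y=0$ and $h_1=0$. It then gives $\nabla h=0$, so $h=0$.

\medskip
\emph{Odd part.} Write $g=u^2d\tau^2+g_\Omega$ with $\Omega=\{\rho\geq1\}\times S^{m-1}$. Then $h=2u^2d\tau\cdot\vartheta$ for a $1$-form $\vartheta$ on $\Omega$ that is smooth up to the boundary. The linearized equation contains $\delta_{g_\Omega}(u^3d\vartheta)=0$. Integration by parts gives $\int u^3|d\vartheta|^2=0$, so $\vartheta=d\psi$. Since $|\vartheta|=O(\rho^{-N})$, we may take $\psi\to0$ at infinity. Now ($*$) applies to $V=\psi\,\partial_\tau$.

\medskip
\emph{Even part.} Here $h$ is a variation of the pair $(u,g_\Omega)$, which we denote by a dot. Following \cite{AM17}, put
\[
\hat g=(1-u^2)^{2/N}g_\Omega,\qquad \phi=\log\frac{1+u}{1-u}.
\]
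In terms of $\hat g$, the Ricci-flat equations become
\begin{equation}\label{eq:static}
\Delta\phi=0,\qquad
\Ric=\coth\phi\,\nabla^2\phi-\frac1N\,d\phi\otimes d\phi+\frac1N|\nabla\phi|^2\hat g.
\end{equation}
For the Schwarzschild metric, $\hat g=ds^2+g_{S^{m-1}}$ with $s\geq0$, and $\phi=Ns$. By the decay of $h$, the variations of $\phi$ and $\hat g$ are bounded on this cylinder, with all their derivatives.

The Bochner formula and \eqref{eq:static} give
\[
\Delta|\nabla\phi|^2-\coth\phi\,\langle\nabla|\nabla\phi|^2,\nabla\phi\rangle=2|\nabla^2\phi|^2.
\]
Since $\nabla^2\phi=0$ on the cylinder, the variation $F$ of $|\nabla\phi|^2$ satisfies
\[
\Delta F=\coth\phi\,\langle\nabla F,\nabla\phi\rangle.
\]
The function $F$ is bounded. It vanishes at $s=0$, because every smooth circle-invariant metric has $|du|=N/2$ at the core. The function $\cosh\phi$ is an unbounded positive solution of the same equation. The maximum principle gives $|F|\leq\mu\cosh\phi$ for every $\mu>0$, so $F=0$.

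Next we subtract a Lie derivative $\mathcal L_Vg$ from $h$. The $\partial_s$-component of $V$ is $\dot\phi/N$, which makes the new variation of $\phi$ zero. Its spherical component is found by integrating in $s$ so that the mixed components of the variation of $\hat g$ vanish. On the cylinder, $V$ and its derivatives are $O(1+s)$. Since $F=0$, the $ds^2$-component vanishes too. The variation of $\hat g$ is now a family $\varkappa(s)$ of symmetric tensors on $S^{m-1}$, growing at most linearly. The linearization of \eqref{eq:static} gives
\[
\tr\partial_s\varkappa=0,\qquad \delta\partial_s\varkappa=0,\qquad
\partial_s^2\varkappa+N\coth(Ns)\,\partial_s\varkappa=2\left(\Ric'(\varkappa)-N\varkappa\right),
\]
where $\Ric'$ is now taken on the sphere.

Let $y(s)$ be the $L^2$ product of $\varkappa(s)$ with a trace-free, divergence-free eigentensor of the operator $L$ of the sphere. Its eigenvalue $\mu$ is positive, and
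\[
(\sinh(Ns)\,y')'=\mu\sinh(Ns)\,y.
\]
A nonzero solution that is smooth at $s=0$ is monotone and grows exponentially. So $y=0$ for every such eigentensor, and therefore $\partial_s\varkappa=0$. Then $\Ric'(\varkappa)=N\varkappa$. The round sphere has no nontrivial infinitesimal Einstein deformations (\cite[Chapter~12]{Be87}), so $\varkappa$ is a Lie derivative of $g_{S^{m-1}}$.

Absorbing this into $V$, we have $h=\mathcal L_Vg$, with $V$ tangent to $\Omega$ and bounded near the core. By averaging, we may assume that $V$ is invariant under the antipodal map. In Euclidean coordinates $z$ on the end of $\Omega$, we have $\partial^lV=O(\rho^{1-l}\log\rho)$ and $g_\Omega=dz^2+O(\rho^{-N})$. Hence $\partial_iV_j+\partial_jV_i=O(\rho^{-N}\log\rho)$, with one more power of decay for each derivative. The second derivatives of $V$ are linear combinations of first derivatives of this tensor, so $\partial^2V=O(\rho^{-N-1}\log\rho)$. As $N\geq2$, it follows that
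\[
V=Az+V_\infty+o(1),
\]
with $A$ skew-symmetric and $V_\infty$ constant. Antipodal invariance gives $V_\infty=0$. The field $Az$ is a Killing field of $Z_S$. After subtracting it, ($*$) gives $h=0$.
\end{proof}

\section{Proof of Main Theorem}

Propositions~\ref{proposition:product} and~\ref{proposition:schw} verify the hypotheses of Theorem~\ref{theorem:gluing} in Case S. So for a sufficiently large even $q$, the manifold $Y_q$ has a $G$-invariant nondegenerate metric with $\Ric=2g$. Fix such a $q$ and this metric.

Its nondegeneracy and Proposition~\ref{proposition:AH} verify the hypotheses in Case A. So for every large odd $p$, the manifold $\overline M_p$ has a metric with $\Ric=2g$ and volume $O(1/p)$. Lift this metric to the double cover $M_p$. By Proposition~\ref{proposition:topology},
\[
M_p\cong(S^3\times S^d)^{\#(2k+1)}
\]
for every such $p$. When the Einstein constant is fixed, the volume is constant on each component of the moduli space (\cite[Corollary~12.52]{Be87}). The metrics therefore lie in infinitely many components. This proves the Main Theorem.

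For Corollary~\ref{corollary}, use the product metric for $n=1$, the Main Theorem for odd $n\geq3$, and Theorem~\ref{theorem:known} for even $n$. In dimension six, $\chi((S^3\times S^3)^{\#n})=2-2n$ is divisible by $4$ exactly when $n$ is odd. \qed

\begin{thebibliography}{JKPW26}

\bibitem[AM17]{AM17} V.~Agostiniani and L.~Mazzieri, \emph{On the geometry of the level sets of bounded static potentials}, Comm. Math. Phys. 355 (2017).

\bibitem[An06]{An06} M.~T.~Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006).

\bibitem[AH88]{AH88} M.~Atiyah and N.~Hitchin, \emph{The geometry and dynamics of magnetic monopoles}, Princeton University Press, 1988.

\bibitem[Be87]{Be87} A.~L.~Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[BG67]{BG67} D.~E.~Blair and S.~I.~Goldberg, \emph{Topology of almost contact manifolds}, J. Differential Geom. 1 (1967).

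\bibitem[BGK05]{BGK05} C.~P.~Boyer, K.~Galicki and J.~Koll\'ar, \emph{Einstein metrics on spheres}, Ann. of Math. 162 (2005).

\bibitem[CS26]{CS26} A.~C.-P.~Chu and D.~Stern, \emph{A variational construction for Einstein metrics on connected sums of $S^2\times S^2$}, arXiv:2610.29882.

\bibitem[Fo19]{Fo19} L.~Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. 112 (2019).

\bibitem[Fu66]{Fu66} T.~Fujitani, \emph{Complex-valued differential forms on normal contact Riemannian manifolds}, T\^ohoku Math. J. 18 (1966).

\bibitem[GM86]{GM86} G.~W.~Gibbons and N.~S.~Manton, \emph{Classical and quantum dynamics of BPS monopoles}, Nuclear Phys. B 274 (1986).

\bibitem[Hi00]{Hi00} N.~Hitchin, \emph{$L^2$-cohomology of hyperk\"ahler quotients}, Comm. Math. Phys. 211 (2000).

\bibitem[JKPW26]{JKPW26} D.~Jeong, I.-K.~Kim, J.~Park and J.~Won, \emph{Sasaki-Einstein metrics on connected sums of $S^3\times S^4$}, arXiv:2608.29695.

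\bibitem[Kod04]{Kod04} H.~Kodama, \emph{Perturbative uniqueness of black holes near the static limit in all dimensions}, Progr. Theoret. Phys. 112 (2004).

\bibitem[Ko07]{Ko07} J.~Koll\'ar, \emph{Einstein metrics on connected sums of $S^2\times S^3$}, J. Differential Geom. 75 (2007).

\bibitem[LS26]{LS26} M.~Li and S.~Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem[Li20]{Li20} Y.~Li, \emph{Iterated collapsing phenomenon on $G_2$-manifolds}, arXiv:2011.11168.

\bibitem[LST25]{LST25} Y.~Liu, T.~Sano and L.~Tasin, \emph{Infinitely many families of Sasaki-Einstein metrics on spheres}, J. Differential Geom. (2025), arXiv:2203.08468.

\bibitem[Oz26]{Oz26} T.~Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem[Se91]{Se91} W.~Seaman, \emph{Harmonic two-forms in four dimensions}, Proc. Amer. Math. Soc. 112 (1991).

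\bibitem[Sen97]{Sen97} A.~Sen, \emph{A note on enhanced gauge symmetries in M- and string theory}, J. High Energy Phys. 09 (1997).

\bibitem[SY91]{SY91} J.-P.~Sha and D.~Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. 33 (1991).

\bibitem[Sm62a]{Sm62a} S.~Smale, \emph{On the structure of $5$-manifolds}, Ann. of Math. 75 (1962).

\bibitem[Sm62b]{Sm62b} S.~Smale, \emph{On the structure of manifolds}, Amer. J. Math. 84 (1962).

\bibitem[St26]{St26} \emph{Static systems with many black holes and positive cosmological constant}, preprint, arXiv:2612.13691.

\bibitem[Wa13]{Wa13} T.~Walpuski, \emph{$G_2$-instantons on generalised Kummer constructions}, Geom. Topol. 17 (2013).

\end{thebibliography}

\end{document}
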